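\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[Thm]{Question}
\numberwithin{equation}{section}

\title{Very big bi-Lipschitz pieces in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but an $\eps$-portion of any ball in a uniformly $d$-rectifiable subset of $\R^n$ can be moved into a $d$-plane by one bi-Lipschitz homeomorphism of $\R^n$, with constant polynomial in $1/\eps$. This removes the extra ambient dimensions from the theorem of David and Semmes on very big pieces of bi-Lipschitz images. We also prove that, for $d<n$, a bi-Lipschitz map from any subset of $[0,1]^d$ into $\R^n$ agrees off a set of measure $\eps$ with a $(C/\eps)$-bi-Lipschitz homeomorphism of $\R^n$. The order $1/\eps$ is optimal for $d=2$ and $n=3$.
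\end{abstract}

\maketitle

\section{Introduction}

In 1991, David and Semmes \cite{DS91} characterized the $d$-dimensional Ahlfors regular subsets of $\R^n$ on which all singular integrals with smooth odd Calder\'on--Zygmund kernels are bounded on $L^2$. These are now called \emph{uniformly rectifiable} sets. By definition, a fixed fraction of each ball in such a set lies in a Lipschitz image of a $d$-dimensional ball; see Section \ref{sec:prelim}. One of their characterizations improves the fixed fraction to almost everything, and the Lipschitz map to a bi-Lipschitz embedding of $\R^d$. In exchange, the ambient space has to be enlarged.

\begin{Thm}[{\cite[Condition (C5)]{DS91}}]\label{thm:DS}
Let $E\subset\R^n$ be uniformly $d$-rectifiable and let $n^*=\max\{n,2d+1\}$. For each $\eps>0$ there is $M\geq1$ such that, for all $x\in E$ and $r>0$, some $M$-bi-Lipschitz map $F:\R^d\to\R^{n^*}$ satisfies $\HH^d(E\cap B(x,r)\setminus F(\R^d))\leq\eps r^d$.
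\end{Thm}

The number $n^*$ comes from an extension theorem: a bi-Lipschitz map from a subset of $\R^d$ into $\R^n$ extends to a bi-Lipschitz embedding of $\R^d$ into $\R^{n^*}$ \cite[Section 17]{DS91}. MacManus \cite{Mac95} showed that no enlargement is needed when $d=1$ and $n=2$. For surfaces in $\R^3$, however, extension can fail for topological reasons. For instance, two concentric annuli can be mapped onto linked bands.

It is natural to ask whether the extra dimensions are needed in Theorem \ref{thm:DS}, where a set of small measure may be discarded. The closest result is due to Azzam and Schul \cite{AS12}, who answered a related question of Hofmann. Refining a theorem of Jones \cite{Jon88}, they decomposed a Lipschitz map, up to a small error, into boundedly many pieces each of which has a bi-Lipschitz extension with the same target. It follows that, inside $\R^n$, one bi-Lipschitz image of $\R^d$ covers a small fixed fraction of $E\cap B(x,r)$, and that a number of such images depending on $\eps$ cover all but $\eps r^d$. Another proof of the first statement was recently given by Bortz, Hyde, and Sharp \cite{BHS26}. Very big pieces inside $\R^n$ were obtained by David and Toro \cite[Theorem 14.1]{DT12} under the additional assumption of Reifenberg flatness.

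Our main theorem removes the extra dimensions for all uniformly rectifiable sets. To our knowledge this was open whenever $d\geq2$ and $n\leq2d$. The plane that we find is moreover unknotted. Throughout, $1\leq d<n$ and $\R^d$ is identified with $\R^d\times\{0\}\subset\R^n$.

\begin{Thm}\label{thm:sets}
Let $E\subset\R^n$ be uniformly $d$-rectifiable. There are $C,\gamma\geq1$ such that, for all $x\in E$, $r>0$, and $\eps\in(0,1)$, some $C\eps^{-\gamma}$-bi-Lipschitz homeomorphism $F:\R^n\to\R^n$ satisfies
\[ \HH^d\big(E\cap B(x,r)\setminus F(\R^d)\big)\leq\eps r^d. \]
\end{Thm}

The constants $C$ and $\gamma$ depend only on $n$ and the uniform rectifiability constant of $E$. A power of $1/\eps$ is necessary even for the round sphere; see Proposition \ref{prop:lower}. In codimension one, the theorem places all but an $\eps$-portion of $E\cap B(x,r)$ on the common boundary of two complementary bi-Lipschitz half-spaces.

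The same construction gives a Lusin-type substitute for the extension theorem in every positive codimension. Here the parametrization is prescribed, and the bound is linear.

\begin{Thm}\label{thm:maps}
Let $A\subset[0,1]^d$ and let $f:A\to\R^n$ be $L$-bi-Lipschitz. For each $\eps\in(0,1)$ there is a $(C/\eps)$-bi-Lipschitz homeomorphism $F:\R^n\to\R^n$ such that
\[ \HH^d(\{u\in A: F(u)\neq f(u)\})\leq\eps. \]
The constant $C$ depends only on $n$ and $L$.
\end{Thm}

For $d=2$ and $n=3$ the order $1/\eps$ is optimal, already for one fixed smooth map (Proposition \ref{prop:lower}). The statement is false for $d=n$, since $f$ may preserve orientation on one cube and reverse it on another. When $d=n$ and $A$ is the whole cube, a uniform extension off a small set follows from the factorization theorem of David, Romney, and Schul \cite{DRS24}.

Several ingredients of the proofs are known. We use the corona decomposition of David and Semmes \cite{DS91,DS93}, Dorronsoro's theorem \cite{Dor85}, and randomly shifted grids as in \cite{NTV03}. The strategy of approximating by almost affine maps, deleting collars of stopping cubes, and shuffling what remains appears in \cite{DRS24}; see also \cite{AS12}. We build the homeomorphism one cell at a time along a nested family of sets, as MacManus \cite{Mac99} and Honeycutt and Vellis \cite{HV25} do for arcs through uniformly disconnected sets.

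Two further ideas are needed for Theorem \ref{thm:maps}. First, clusters of $f(A)$ that lie in disjoint boxes may be interlaced in $A$. We therefore do not try to separate them inside $\R^d$. We place them at different heights above $\R^d$, and remove all the heights at the end by a single shear. Second, we prescribe affine boundary values on every box, so that distortion does not accumulate from one generation to the next.

We do not determine the best exponents in the remaining cases.

\begin{quest}
Can $\gamma$ in Theorem \ref{thm:sets} be chosen to depend only on $n$? For $4\leq n<2d$, can the bound in Theorem \ref{thm:maps} be improved to $C\eps^{-1/\lfloor n/2\rfloor}$?
\end{quest}

\subsection{Two consequences}
The first consequence concerns arbitrary Lipschitz images. We write $\HH^d_\infty$ for Hausdorff content.

\begin{Cor}\label{cor:lip}
For each $\eps>0$ there is $M(n,\eps)$ with the following property. If $f:[0,1]^d\to\R^n$ is $1$-Lipschitz, then $\HH^d_\infty(f([0,1]^d)\setminus F(\R^d))\leq\eps$ for some $M$-bi-Lipschitz homeomorphism $F$ of $\R^n$.
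\end{Cor}

The second replaces the cube in Theorem \ref{thm:maps} by a uniformly rectifiable set.

\begin{Cor}\label{cor:ur}
Let $E\subset\R^n$ be uniformly $d$-rectifiable, let $x\in E$, and let $f$ be an $L$-bi-Lipschitz map from a subset of $E\cap B(x,r)$ into $\R^n$. For each $\eps>0$, the map $f$ agrees off a set of $\HH^d$-measure at most $\eps r^d$ with an $M$-bi-Lipschitz homeomorphism of $\R^n$. Here $M$ depends only on $n$, $L$, $\eps$, and the uniform rectifiability constant.
\end{Cor}

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains definitions and elementary lemmas. In Section \ref{sec:approx} we show that, between consecutive bad scales, the set or map under study is well approximated by a homeomorphism of $\R^n$. In Section \ref{sec:decomp} we cut along thin walls and enclose most of the set in a finite tree of boxes. The main construction is in Section \ref{sec:cell}, where we map one box onto a cube and send its children to prescribed positions. These maps are assembled in Section \ref{sec:proof}, which contains the proofs of the theorems and corollaries. The lower bounds are proved in Section \ref{sec:lower}.

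\section{Preliminaries}\label{sec:prelim}

We write $B(x,r)$ for the closed ball and $Q(x,r)$ for the cube $x+[-r,r]^n$. If $B=B(x,r)$, then $cB=B(x,cr)$. The orthogonal projection onto a subspace $V$ is $\pi_V$. We normalize $\HH^d$ so that it equals Lebesgue measure $|\cdot|$ on $\R^d$. A \emph{dyadic number} is one of $1,\frac12,\frac14,\dots$.

A map $F$ is \emph{$(a,b)$-bi-Lipschitz} if
\[ a^{-1}|x-y|\leq|F(x)-F(y)|\leq b|x-y| \]
for all $x,y$ in its domain, and \emph{$a$-bi-Lipschitz} if this holds with $b=a$. A homeomorphism is \emph{supported} in a set if it is the identity off the interior of that set.

\subsection{Boxes}
A \emph{box} is a product of $n$ nondegenerate compact intervals. For a box $R$, let $R^{(t)}=\{x\in R:\dist(x,\partial R)\geq t\}$. Given two boxes, there is a unique affine map with positive diagonal linear part that takes the first onto the second. We call it the \emph{standard map}.

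\begin{Lem}\label{lem:glue}
Let $F$ be an $(a,b)$-bi-Lipschitz homeomorphism of $\R^n$. Let $P_1,\dots,P_k$ be compact convex sets with disjoint interiors and convex images $F(P_i)$. Let $F_i:P_i\to F(P_i)$ be $(a,b)$-bi-Lipschitz homeomorphisms equal to $F$ on $\partial P_i$. Then replacing $F$ by $F_i$ on each $P_i$ gives an $(a,b)$-bi-Lipschitz homeomorphism.
\end{Lem}

\begin{proof}
The new map is a bijection. Every segment splits into finitely many closed segments, on each of which the new map equals $F$ or some $F_i$. The same is true of its inverse.
\end{proof}

The next lemma opens a thin collar. Only one of the two bounds depends on its thickness.

\begin{Lem}\label{lem:box}
Let $a\geq1$, $\ell>0$, and $0<\delta\leq1$. Let $P'\subset P$ and $S'\subset S$ be two pairs of concentric boxes with all sides in $[\ell/a,a\ell]$, such that $\dist(P',\partial P)\geq\delta\ell$ and $\dist(S',\partial S)\geq\ell/a$. Then there is a $(C,C/\delta)$-bi-Lipschitz homeomorphism $P\to S$, with $C=C(n,a)$, which equals the standard map $P\to S$ on $\partial P$ and the standard map $P'\to S'$ on $P'$.
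\end{Lem}

\begin{proof}
Center all four boxes at $0$, and let $p_k'$ and $p_k$ be the half-sides of $P'$ and $P$. Parametrize the closed shell between them by
\[ \Psi_P(\xi,t)=\big(((1-t)p_k'+tp_k)\xi_k\big)_{k=1}^n,\qquad \xi\in\partial[-1,1]^n,\quad t\in[0,1]. \]
This map is $C\ell$-Lipschitz. Its inverse is given by
\[ t=\max_k\frac{|x_k|-p_k'}{p_k-p_k'},\qquad \xi_k=\frac{x_k}{(1-t)p_k'+tp_k}, \]
and is $C/(\delta\ell)$-Lipschitz. Likewise $\Psi_S$ is $C\ell$-Lipschitz and $\Psi_S^{-1}$ is $C/\ell$-Lipschitz. Use $\Psi_S\circ\Psi_P^{-1}$ on the shell and the standard map on $P'$. The two bounds follow by splitting segments at $\partial P'$ and at $\partial S'$.
\end{proof}

\subsection{Simple maps}
If $\psi:\R^n\to\R^n$ is $\frac12$-Lipschitz, then $\id+\psi$ is a $2$-bi-Lipschitz homeomorphism of $\R^n$. We call a composition of at most $m$ such maps \emph{$m$-simple}.

\begin{Lem}\label{lem:simple}
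Let $x\in\R^n$ and $r>0$.
\begin{enumerate}[(a)]
\item If $|\xi|\leq r$, then some $2$-bi-Lipschitz homeomorphism supported in $B(x,3r)$ equals the translation by $\xi$ on $B(x,r)$.
\item If $H$ is $m$-simple, then some $2^m$-bi-Lipschitz homeomorphism supported in $B(x,2^mr)$ equals $H-H(x)+x$ on $B(x,r)$.
\item A $b$-bi-Lipschitz linear map of $\R^n$ with positive determinant is $m(n,b)$-simple.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), take $\id+\chi\xi$, where $\chi$ is a $(2r)^{-1}$-Lipschitz function equal to $1$ on $B(x,r)$ and to $0$ off $B(x,3r)$.

For (b), after translations we may assume that $x=0$ and that each factor $\id+\psi_j$ of $H$ fixes $0$. The first $j-1$ factors map $B(0,r)$ into $B(0,2^{j-1}r)$. Define $\varphi_j(t\xi)=\max\{0,\min\{t,2^jr-t\}\}\,\xi$ for $t\geq0$ and $|\xi|=1$. This map is $1$-Lipschitz, is the identity on $B(0,2^{j-1}r)$, and vanishes off $B(0,2^jr)$. Replace each $\psi_j$ by $\psi_j\circ\varphi_j$.

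For (c), write the map as $e^Ue^V$, with $U$ skew-symmetric, $V$ symmetric, $\|U\|\leq\pi$, and $\|V\|\leq\log b$. Both $e^{U/k}$ and $e^{V/k}$ are $1$-simple once $k\geq k(b)$.
\end{proof}

We also need McShane's extension formula with an additive error.

\begin{Lem}\label{lem:mcshane}
Let $X\subset\R^n$ be nonempty, and let $e:X\to\R^n$ and $s:X\to[0,\infty)$ satisfy $|e(x)-e(y)|\leq s(y)+b|x-y|$ for all $x,y\in X$. Then there is a $\sqrt n\,b$-Lipschitz map $\psi:\R^n\to\R^n$ with
\[ |\psi(x)-e(x)|\leq2\sqrt n\,(s(y)+b|x-y|)\qquad\text{for all }x,y\in X. \]
\end{Lem}

\begin{proof}
Set $\psi_k(z)=\inf_{y\in X}(e_k(y)+s(y)+b|z-y|)$. For $x,y\in X$ the hypothesis gives $e_k(x)\leq\psi_k(x)\leq e_k(x)+2(s(y)+b|x-y|)$. In particular $\psi_k$ is finite, and hence $b$-Lipschitz.
\end{proof}

\subsection{Uniform rectifiability and affine approximation}
A closed set $E\subset\R^n$ with more than one point is \emph{uniformly $d$-rectifiable} with constant $C_0$ if the following hold for all $x\in E$ and $0<r<\diam E$. First,
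\[ C_0^{-1}r^d\leq\HH^d(E\cap B(x,r))\leq C_0r^d. \]
Second, some $C_0$-Lipschitz image of a ball of radius $r$ in $\R^d$ meets $E\cap B(x,r)$ in a set of measure at least $r^d/C_0$.

The union of a bounded uniformly rectifiable set with a $d$-plane that meets it is uniformly rectifiable, with constant depending only on $n$ and $C_0$. We may therefore assume that $E$ is unbounded. Then $E$ has nested Borel partitions $\Delta_j$, $j\in\Z$, into \emph{cubes} with diameter comparable to $2^j$ and measure comparable to $2^{jd}$ \cite[Chapter I.3]{DS93}. A family $\mathcal A$ of cubes is \emph{$C$-Carleson} if $\sum_{I\in\mathcal A,\,I\subset J}\HH^d(I)\leq C\HH^d(J)$ for every cube $J$. The following is the corona decomposition.

\begin{Lem}[{\cite{DS91}, \cite[Chapter I.3]{DS93}}]\label{lem:corona}
For each $\beta>0$, the cubes of $E$ can be partitioned into a family of exceptional cubes and a collection of regions $\mathcal S$, with the following properties.
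\begin{enumerate}[(a)]
\item Each region has a top cube containing all its other cubes, and includes every cube lying between one of its cubes and its top.
\item The exceptional cubes and the tops form a $C(n,C_0,\beta)$-Carleson family.
\item For each region $\mathcal S$ there is a $\beta$-Lipschitz graph $\Gamma_{\mathcal S}$ over a $d$-dimensional subspace $V_{\mathcal S}$ such that $\dist(x,\Gamma_{\mathcal S})\leq\beta\diam I$ whenever $I\in\mathcal S$, $x\in E$, and $\dist(x,I)\leq\diam I$.
\end{enumerate}
\end{Lem}

For a half-open dyadic cube $I\subset\R^d$, let $x_I$ be its center and $\ell(I)$ its side. We use the following standard consequence of Dorronsoro's theorem.

\begin{Lem}[{\cite{Dor85}; see also \cite{Jon88}}]\label{lem:dorr}
Let $f:\R^d\to\R^n$ be $L$-Lipschitz, let $a\geq1$, and let $\beta>0$. Consider the dyadic cubes $I\subset[0,1)^d$ for which no affine map is uniformly within $\beta\ell(I)$ of $f$ on $B(x_I,a\ell(I))$. The sum of their measures is at most $C(n,L,a,\beta)$.
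\end{Lem}

\section{Approximation between bad scales}\label{sec:approx}

We prove the two theorems together. In Theorem \ref{thm:maps}, the map extends to the closure of $A$. Hence, after rescaling, it suffices to consider the following two settings.
\begin{enumerate}
\item[(M)] The set $A\subset[0,(4nL)^{-1}]^d$ is compact and $f:A\to\R^n$ is $L$-bi-Lipschitz. We put $Y=f(A)$ and $g=f^{-1}$, and let $\mu$ be the image under $f$ of Lebesgue measure on $A$. The \emph{data} are $n$ and $L$.
\item[(S)] The set $E$ is unbounded and uniformly $d$-rectifiable with constant $C_0$, and $x_0\in E$. We put $Y=E\cap B(x_0,\frac18)$ and $\mu=\HH^d|_Y$. The \emph{data} are $n$ and $C_0$.
\end{enumerate}
Unless stated otherwise, $C$ denotes a constant that depends only on the data. In both settings $\diam Y\leq\frac14$ and $\mu(Y)\leq C$.

A \emph{system of bad scales} specifies, for each dyadic number $t$, a Borel set of points of $Y$ for which $t$ is \emph{bad}. For the other points $t$ is \emph{good}. Let $N(y)$ be the number of bad scales of $y$. For dyadic $r$, let $s_r(y)$ be the largest bad scale of $y$ that is at most $r$, with $s_r(y)=0$ if there is none. The goal of this section is the next proposition. It is important that $m$ does not depend on $\eta$.

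\begin{Prop}\label{prop:approx}
There is $m\in\N$, depending only on the data, such that for each $\eta\in(0,1)$ there are a system of bad scales and a constant $C_\eta\geq1$, depending only on $\eta$ and the data, with the following properties.
\begin{enumerate}
\item[(A1)] We have $\int N\,d\mu\leq C_\eta$. In setting (S), also $\mu(\{N>K\})\leq C_\eta e^{-K/C_\eta}$ for all $K\in\N$.
\item[(A2)] If $r$ is dyadic and $X\subset Y$ is nonempty with $\diam X\leq2nr$, then there are an $m$-simple map $H$ and a map $g_X:X\to\R^d$ such that
\[ |H(x)-g_X(x)|\leq\eta\big(C_\eta s_r(y)+|x-y|\big)\qquad\text{for all }x,y\in X. \]
In setting (M), $g_X=g|_X$.
\end{enumerate}
\end{Prop}

In the next two lemmas, $\beta>0$ is sufficiently small in terms of the data. The constant in (A1) may depend on $\beta$, but the constants called $C$ do not.

\begin{Lem}\label{lem:M}
In setting (M) there is a system of bad scales satisfying (A1) and the following. If $X$ and $r$ are as in (A2) and $r$ is good for some $y_0\in X$, then there is a $2L$-bi-Lipschitz linear map $D:\R^d\to\R^n$ with
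\begin{equation}\label{eq:M}
|x-y-D(g(x)-g(y))|\leq C\big(s_r(y)+\beta|x-y|\big)\qquad\text{for all }x,y\in X.
\end{equation}
\end{Lem}

\begin{proof}
Extend $f$ to an $L$-Lipschitz map on $\R^d$ by Kirszbraun's theorem, and put $L_0=2nL$. For a dyadic cube $I\subset[0,1)^d$, let $B_I=B(x_I,2L_0\ell(I))\subset\R^d$ and let $D_I$ be the mean of the derivative of $f$ on $I$. Then $\|D_I\|\leq L$. Call $I$ \emph{flat} if
\begin{enumerate}[(i)]
\item some affine map $a_I$ satisfies $|f-a_I|\leq\beta\ell(I)$ on $B_I$, and
\item every point of $I$ is within $\beta\ell(I)$ of $A$.
\end{enumerate}
Let $I$ be flat and let $a_I'$ be the linear part of $a_I$. Integrating along lines parallel to the axes gives
\begin{equation}\label{eq:means}
\|D_J-a_I'\|\leq C\beta\qquad\text{if }J\subset B_I\text{ and }\ell(J)=\ell(I).
\end{equation}
Given a unit vector $\xi$, choose $u,v\in A$ within $\beta\ell(I)$ of the points $x_I\pm\frac13\ell(I)\xi$. By (i) and \eqref{eq:means}, the vector $f(u)-f(v)$ is within $C\beta\ell(I)$ of $\frac23\ell(I)D_I\xi$. Its length is at least $(\frac23-2\beta)\ell(I)/L$. Hence $|D_I\xi|\geq1/(2L)$, and $D_I$ is $2L$-bi-Lipschitz.

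The cubes that fail (i) have bounded total measure by Lemma \ref{lem:dorr}. If $I$ meets $A$ and fails (ii), then a portion of $I$ bounded below in terms of $n$ and $\beta$ consists of points $z$ with $\frac12\beta\ell(I)\leq\dist(z,A)\leq\sqrt d\,\ell(I)$. A given $z$ satisfies these inequalities for a bounded number of sizes $\ell(I)$. So these cubes also have bounded total measure.

Next we define \emph{tops}. The cube $[0,1)^d$ is a top of generation $0$. If $I$ is a top of generation $k$, then the maximal dyadic cubes $J\subset I$ with $\|D_J-D_I\|>\beta$ are tops of generation $k+1$. Let $M_k$ be the dyadic martingale of the derivative of $f$, stopped at the tops of generation $k$. The increments $M_{k+1}-M_k$ are orthogonal in $L^2$ for the Hilbert--Schmidt norm, and have norm greater than $\beta$ on the tops of generation $k+1$. Thus the tops have total measure at most $1+dL^2/\beta^2$.

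Declare $t$ bad for $y$ if the dyadic cube of side $t$ containing $g(y)$ is a top or is not flat. The last two paragraphs give (A1).

Let $I_0$ be the cube of side $r$ containing $g(y_0)$, which is flat, and put $D=D_{I_0}$. Let $x,y\in X$, $u=g(x)$, and $v=g(y)$. If $|u-v|\leq L_0s_r(y)$, then \eqref{eq:M} is immediate. Otherwise let $t$ be the least dyadic number with $|u-v|\leq L_0t$. Since $\diam g(X)\leq L_0r$, we have $s_r(y)<t\leq r$. Let $I\subset I'$ be the cubes of sides $t$ and $r$ containing $v$.

All cubes from $I$ to $I'$ are flat and none is a top. So $I$ and $I'$ lie in the same smallest top, and $\|D_I-D_{I'}\|\leq2\beta$. Since $I'\subset B_{I_0}$, inequality \eqref{eq:means} gives $\|D_{I'}-D\|\leq C\beta$. Therefore $\|a_I'-D\|\leq C\beta$. Finally $u,v\in B_I$ and $t\leq|u-v|$, so
\[ |f(u)-f(v)-D(u-v)|\leq2\beta t+C\beta|u-v|\leq C\beta|x-y|.\qedhere \]
\end{proof}

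\begin{Lem}\label{lem:S}
In setting (S) there is a system of bad scales satisfying (A1) and the following. If $X$ and $r$ are as in (A2) and $r$ is good for some $y_0\in X$, then there is a $d$-dimensional subspace $V$ with
\begin{equation}\label{eq:S}
|\pi_{V^\perp}(x-y)|\leq C\big(s_r(y)+\beta|x-y|\big)\qquad\text{for all }x,y\in X.
\end{equation}
\end{Lem}

\begin{proof}
Apply Lemma \ref{lem:corona}. After a fixed shift of the generations, we can assign to each $y\in Y$ and each dyadic $t$ a cube $I_t(y)\ni y$ with $4nt\leq\diam I_t(y)\leq Ct$, so that $I_{t/2}(y)$ is a child of $I_t(y)$. Declare $t$ bad for $y$ if $I_t(y)$ is exceptional or a top.

Let $C'$ be the Carleson constant of the exceptional cubes and tops, and let $k=\lceil2C'\rceil$. For a cube $J$, let $N_J(y)$ count the cubes of this family that contain $y$ and descend from $J$, including $J$ itself. For $j\geq1$, the set $\{N_J\geq j\}$ is a disjoint union of cubes $I$, on each of which $N_J=j-1+N_I$. By Chebyshev's inequality, $N_I>k$ on at most half of $I$. Hence
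\[ \HH^d(\{N_J\geq j+k\})\leq\tfrac12\HH^d(\{N_J\geq j\}). \]
There are boundedly many cubes $I_1(y)$ with $y\in Y$, so (A1) follows.

If $I_t(y)$ belongs to a region $\mathcal S$, then Lemma \ref{lem:corona}(c) gives
\begin{equation}\label{eq:slab}
|\pi_{V_{\mathcal S}^\perp}(z-y)|\leq C\beta t\qquad\text{for all }z\in E\cap B(y,4nt).
\end{equation}
Let $V$ be the subspace of the region containing $I_r(y_0)$. Let $x,y\in X$. We may assume that $|x-y|>2ns_r(y)$. The least dyadic $t$ with $|x-y|\leq2nt$ then satisfies $s_r(y)<t\leq r$. So $I_t(y)$ and $I_r(y)$ lie in the same region. Call its subspace $V'$. By \eqref{eq:slab}, $|\pi_{(V')^\perp}(x-y)|\leq C\beta|x-y|$. It remains to show that $a=\|\pi_{V^\perp}\pi_{V'}\|$ is at most $C\beta$.

Suppose that $a>\beta$, and choose a unit vector $\nu\in V^\perp$ with $|\pi_{V'}\nu|=a$. Let $z\in E\cap B(y_0,r)$. Applying \eqref{eq:slab} at scale $r$ around $y_0$ and around $y$, we see that $z-y_0$ is within $C\beta r$ of both $V$ and $V'$. Hence $|\langle\pi_{V'}\nu,z-y_0\rangle|\leq C\beta r$. So $z-y_0$ is within $C\beta r/a$ of the $(d-1)$-dimensional subspace $V'\cap(\pi_{V'}\nu)^\perp$. Thus $E\cap B(y_0,r)$ is covered by $C(a/\beta)^{d-1}$ balls of radius $C\beta r/a$. Regularity gives $r^d\leq Cr^d\beta/a$, as required.
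\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Use the system of Lemma \ref{lem:M} or Lemma \ref{lem:S}, with $\beta$ to be chosen. Suppose first that $r$ is bad for every point of $X$. Take $g_X=g|_X$ in setting (M) and $g_X=0$ in setting (S), and let $H$ be a translation that agrees with $g_X$ at one point. Then $|H-g_X|\leq Cr=Cs_r(y)$ on $X$, for every $y\in X$.

Suppose now that $r$ is good for some point of $X$. In setting (M), extend $D$ to $\R^n$ by a linear isometry from $(\R^d)^\perp$ onto $D(\R^d)^\perp$. Since $d<n$, we can make the determinant positive. Let $T$ be the inverse of this extension, and put $g_X=g|_X$ and $e(x)=Dg(x)-x$. In setting (S), let $T$ be a rotation taking $V$ to $\R^d$, and put $g_X=T\pi_V$ and $e=-\pi_{V^\perp}$.

In both settings $g_X=T\circ(\id+e)$ on $X$. By \eqref{eq:M} or \eqref{eq:S}, Lemma \ref{lem:mcshane} applies to $e$. It gives a $C\beta$-Lipschitz map $\psi$ such that $H=T\circ(\id+\psi)$ satisfies
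\[ |H(x)-g_X(x)|\leq C\big(s_r(y)+\beta|x-y|\big)\qquad\text{for all }x,y\in X. \]
Choose $\beta$ with $C\beta\leq\eta/2$, and then $C_\eta\geq C/\eta$ large enough for (A1). By Lemma \ref{lem:simple}(c), $H$ is $m$-simple with $m$ depending only on the data.
\end{proof}

From now until the end of Section \ref{sec:proof} we fix
\begin{equation}\label{eq:constants}
C_1=2^m,\qquad\eta=\frac1{64C_1},\qquad C_2=C_\eta,\qquad C_3=C_2+2n,\qquad\Lambda=6C_1C_3,
\end{equation}
together with the corresponding system of bad scales. These constants depend only on the data.

\section{A decomposition into nested boxes}\label{sec:decomp}

In this section we enclose most of $Y$ in a finite family of nested boxes, with a thin empty collar inside each box. A \emph{tree} is a finite set $\W$ of words in the alphabet $\N$ that contains the empty word $\varnothing$ and every initial segment of each of its words. The \emph{children} of $w$ are the words $wi\in\W$ with $i\in\N$. Fix parameters
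\begin{equation}\label{eq:parameters}
\lambda\geq\max\{8C_3,\,64nC_1^2\},\qquad0<\delta\leq\tfrac1{20},\qquad K\in\N,
\end{equation}
and assume that $\{N\leq K\}$ is nonempty.

\begin{Prop}\label{prop:tree}
There is a tree $\W$ of words of length at most $K$, and for each $w\in\W$ there are a dyadic number $\ell_w$, a box $R_w$ with sides in $[\ell_w,2\ell_w]$, and a nonempty Borel set $Y_w\subset Y\cap R_w^{(4\delta\ell_w)}$, such that the following hold. Write
\begin{gather*}
P_w=R_w^{(\delta\ell_w)},\qquad P_w'=R_w^{(2\delta\ell_w)},\\
\rho_w(x)=\inf_{y\in Y_w}\big(C_2s_{\ell_w}(y)+|x-y|\big),\qquad Z_w=\{y\in Y_w:\rho_w(y)=0\}.
\end{gather*}
\begin{enumerate}
\item[(B1)] The boxes $R_{wi}$ of the children of $w$ lie in $P_w'$ and have disjoint interiors, and $Y_{wi}\subset Y_w$.
\item[(B2)] On $R_{wi}$ we have $\lambda\ell_{wi}\leq\rho_w\leq3\lambda\ell_{wi}$.
\item[(B3)] We have $\mu\big(Y\setminus\bigcup_{w\in\W}Z_w\big)\leq\mu(\{N>K\})+C\delta$.
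\end{enumerate}
\end{Prop}

Note that $\rho_w$ is $1$-Lipschitz on $\R^n$ and that
\begin{equation}\label{eq:rhobound}
\rho_w\leq C_3\ell_w\qquad\text{on }R_w.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Let $\ell_\varnothing=1$, let $R_\varnothing$ be a cube of side $1$ centered at a point of $Y$, and let $Y_\varnothing=\{N\leq K\}$. Suppose that $\ell_w$, $R_w$, and $Y_w$ have been defined. We construct the children of $w$.

Let $a\in[0,\ell_w)^n$. For each dyadic $t\leq\ell_w/4$, divide the $k$-th side of $P_w'$ at those points of $a_k+t\Z$ that have distance at least $t$ from both of its endpoints. The sides of $P_w'$ are longer than $3t$. So this divides $P_w'$ into \emph{boxes of level $t$} with sides in $[t,2t]$, and the division of level $t/2$ refines that of level $t$.

Call a box of level $t$ \emph{small} if $\rho_w\geq\lambda t$ on it. The descendants of a small box are small. By \eqref{eq:parameters} and \eqref{eq:rhobound}, no box of level $\ell_w/4$ is small. \emph{Select} the small boxes whose parents are not small. They have disjoint interiors and cover $P_w'\cap\{\rho_w>0\}$. On a selected box of level $t$,
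\begin{equation}\label{eq:selected}
\lambda t\leq\rho_w\leq2\lambda t+4\sqrt n\,t\leq3\lambda t.
\end{equation}

Say that $x\in Y_w\setminus Z_w$ is \emph{lost} if $\dist(x_k,a_k+t\Z)<4\delta t$ for some coordinate $k$ and some dyadic $t\in[\rho_w(x)/(3\lambda),\rho_w(x)/\lambda]$. There are at most two such $t$, and they do not depend on $a$. If $a$ is chosen uniformly at random, then $x$ is lost with probability at most $16n\delta$. Fix $a$ for which the lost points have measure at most $16n\delta\mu(Y_w)$.

Let $x\in Y_w\setminus Z_w$ be a point that is not lost, and let $R\ni x$ be a selected box, of level $t$. Each face of $R$ lies in a hyperplane of the level $t$ grid or in $\partial P_w'$. Since $\dist(x,\partial P_w')\geq2\delta\ell_w\geq4\delta t$, it follows from \eqref{eq:selected} that $x\in R^{(4\delta t)}$. Choose finitely many selected boxes, each containing such a point, which cover all such points except for a set of measure at most $\delta\mu(Y_w)$. These boxes are the $R_{wi}$, and their levels are the $\ell_{wi}$. Let $Y_{wi}$ consist of the points of $Y_w\cap R_{wi}$ that are not lost. Then (B1) and (B2) hold, the sets $Y_{wi}$ are disjoint, and
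\begin{equation}\label{eq:loss}
\mu\Big(Y_w\setminus\Big(Z_w\cup\bigcup_iY_{wi}\Big)\Big)\leq17n\delta\,\mu(Y_w).
\end{equation}

If $x\in Y_{wi}$, then $\lambda\ell_{wi}\leq\rho_w(x)\leq C_2s_{\ell_w}(x)$. Since $\lambda>C_2$, the point $x$ has a bad scale in $(\ell_{wi},\ell_w]$. Consequently, if $x\in Y_w$, then $w$ has length at most $N(x)\leq K$. So the construction stops, and $x$ belongs to at most $1+N(x)$ of the sets $Y_w$. Summing \eqref{eq:loss} over $w$ gives a total loss of at most $17n\delta\int(1+N)\,d\mu$. Now (B3) follows from (A1).
\end{proof}

For each $w\in\W$, fix a point $y_w\in Y_w$. Let $H_w$ and $g_w$ be the maps given by (A2) for $X=Y_w$ and $r=\ell_w$. Then $H_w$ is $C_1$-bi-Lipschitz and
\begin{equation}\label{eq:close}
|H_w-g_w|\leq\eta\rho_w\qquad\text{on }Y_w.
\end{equation}
In particular, $H_w=g_w$ on $Z_w$. Define the cube $S_w=Q(g_w(y_w),\Lambda\ell_w)$.

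\section{Bi-Lipschitz homeomorphisms of boxes}\label{sec:cell}

Fix $w\in\W$ for this section. For the children of $w$ we abbreviate $\ell_{wi}$, $R_{wi}$, $P_{wi}$, $y_{wi}$ to $\ell_i$, $R_i$, $P_i$, $y_i$. Let $c_i$ be the center of $R_i$, and put
\[ p_i=H_w(c_i),\qquad r_i=\frac{\lambda\ell_i}{2C_1},\qquad B_i=B(p_i,r_i). \]
The next proposition is the main step in both theorems. It allows each child to be sent to a cube of our choice near $g_w(y_i)$.

\begin{Prop}\label{prop:cell}
Let $0<\kappa\leq\Lambda$. Suppose that $b_i\in\R^n$ are points such that the cubes $Q(b_i,2\kappa\ell_i)$ are disjoint and
\begin{equation}\label{eq:targets}
Q(b_i,2\kappa\ell_i)\subset B(g_w(y_i),r_i/8).
\end{equation}
Then there is a $(C',C'/\delta)$-bi-Lipschitz homeomorphism $G_w:P_w\to S_w$ such that
\begin{enumerate}
\item[(G1)] on $\partial P_w$ it equals the standard map $P_w\to S_w$,
\item[(G2)] on $P_i$ it equals the standard map $P_i\to Q(b_i,\kappa\ell_i)$,
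\item[(G3)] on $Z_w$ it equals $g_w$.
\end{enumerate}
The constant $C'$ depends only on $\lambda$, $\kappa$, and the data.
\end{Prop}

We first record how the balls $B_i$ are arranged.

\begin{Lem}\label{lem:balls}
The following hold for all children $i\neq j$.
\begin{enumerate}[(a)]
\item The ball $B_i$ misses $H_w(Z_w)$. If $B_i\cap B_j\neq\emptyset$, then $\ell_i\leq7\ell_j$.
\item We have $|p_i-p_j|\geq(\ell_i+\ell_j)/(2C_1)$.
\item We have $|g_w(y_i)-p_i|\leq r_i/8$.
\item We have $H_w(R_w)\subset B(g_w(y_w),\Lambda\ell_w/3)$ and $B_i\subset S_w$.
\end{enumerate}
\end{Lem}

\begin{proof}
Since $H_w^{-1}(B_i)\subset B(c_i,\lambda\ell_i/2)$, property (B2) gives $\frac12\lambda\ell_i\leq\rho_w\circ H_w^{-1}\leq\frac72\lambda\ell_i$ on $B_i$. This proves (a). The balls $B(c_i,\ell_i/2)\subset R_i$ have disjoint interiors, which proves (b). By \eqref{eq:close}, (B2), \eqref{eq:constants}, and \eqref{eq:parameters},
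\[ |g_w(y_i)-p_i|\leq3\eta\lambda\ell_i+nC_1\ell_i\leq\tfrac3{32}r_i+\tfrac1{32}r_i, \]
which is (c). For $z\in R_w$, inequalities \eqref{eq:rhobound} and \eqref{eq:close} give
\[ |H_w(z)-g_w(y_w)|\leq2nC_1\ell_w+C_3\ell_w\leq\Lambda\ell_w/3. \]
Since $r_i\leq\rho_w(c_i)\leq C_3\ell_w$, this proves (d).
\end{proof}

The next lemma moves many small balls at once. Related statements are \cite[Lemma 4.1]{MS09}, \cite[Lemma 6.4]{DRS24}, and \cite[Theorem 3.1]{DK25}. We need a version in which neither the number of balls nor the range of their sizes is bounded. Recall that $n\geq2$.

\begin{Lem}\label{lem:move}
Let $a\geq1$, let $B_i=B(p_i,r_i)$ be any finite family of balls in $\R^n$, and let $b_i\in\frac14B_i$. Suppose that
\[ \min\{|p_i-p_j|,|b_i-b_j|\}\geq(r_i+r_j)/a\qquad\text{for }i\neq j, \]
and that $r_i\leq ar_j$ whenever $B_i\cap B_j\neq\emptyset$. Then there are $\sigma=\sigma(n,a)>0$ and a $C(n,a)$-bi-Lipschitz homeomorphism, supported in $\bigcup_iB_i$, which equals the translation by $b_i-p_i$ on $B(p_i,\sigma r_i)$ for every $i$.
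\end{Lem}

\begin{proof}
All constants in this proof depend only on $n$ and $a$. Call $i\neq j$ \emph{neighbors} if $B_i$ meets $B_j$. By volume counting, each index has at most $J$ neighbors. Again by volume counting, there is $c>0$ for which we can choose points $m_i\in\frac14B_i$, one at a time, as follows: for every neighbor $j$, the point $m_i$ has distance at least $cr_i$ from $p_j$, from $b_j$, and from $m_j$ if it has already been chosen.

Call a family $(z_i)$ \emph{admissible} if $z_i\in\{p_i,m_i\}$ for all $i$, or if $z_i\in\{m_i,b_i\}$ for all $i$. For a sufficiently small $\tau\in(0,1/(8a)]$, every admissible family satisfies
\[ |z_i-z_j|\geq3\tau\max\{r_i,r_j\}\qquad\text{for }i\neq j. \]
Put $\sigma=\tau/(4a)$.

Consider two admissible families that differ only in their $i$-th points $z_i$ and $z_i'$. The balls $B(z_j,\tau r_j)$ with $j\neq i$ are disjoint and contain neither $z_i$ nor $z_i'$. If one of them meets the segment $[z_i,z_i']$, then $j$ is a neighbor of $i$ and that ball lies in $\frac12B_i$. Replace each resulting chord by a shortest arc on the bounding sphere. We obtain a path from $z_i$ to $z_i'$ in $\frac12B_i$, of length at most $r_i$, whose distance from each $z_j$, $j\neq i$, is at least $\tau r_j$.

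Translate $B(z_i,\sigma r_i)$ along this path in at most $1+1/\sigma$ steps, using Lemma \ref{lem:simple}(a). The composition has bounded bi-Lipschitz constant. It is supported in the $3\sigma r_i$-neighborhood of the path, and hence in $B_i$. It fixes $B(z_j,\sigma r_j)$ pointwise for every $j\neq i$. Indeed, $3\sigma r_i+\sigma r_j\leq\tau r_j$ if $j$ is a neighbor, and otherwise this ball lies in $B_j$, which misses $B_i$.

Color the indices with $J+1$ colors so that neighbors have different colors. The moves belonging to one color are supported in disjoint balls, so by Lemma \ref{lem:glue} they can be made simultaneously. In $J+1$ rounds move every $p_i$ to $m_i$, and in $J+1$ further rounds move every $m_i$ to $b_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
In this proof $C'$ denotes constants that depend only on $\lambda$, $\kappa$, and the data. The map will be a composition $G_w=\Xi\circ\Phi\circ\Theta\circ\Sigma$.

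By \eqref{eq:targets} and Lemma \ref{lem:balls}(c), we have $Q(b_i,2\kappa\ell_i)\subset\frac14B_i$. These cubes are disjoint, so $|b_i-b_j|\geq2\kappa(\ell_i+\ell_j)$. Together with Lemma \ref{lem:balls}(a,b), this verifies the hypotheses of Lemma \ref{lem:move} with $a\leq C'$. Let $\Phi$ be the resulting homeomorphism. Fix $\theta>0$, depending only on $\lambda$, $\kappa$, and the data, such that
\[ \theta\leq\min\{\kappa,(2nC_1^2)^{-1}\} \]
and such that $\Phi$ translates $Q(p_i,\theta\ell_i)$ onto $Q(b_i,\theta\ell_i)$ for every $i$.

\emph{Step 1: shrinking the children.} By Lemma \ref{lem:box}, there is a $(C',C'/\delta)$-bi-Lipschitz homeomorphism $\Sigma_i$ of $R_i$ that fixes $\partial R_i$ pointwise and restricts to the standard map $P_i\to Q(c_i,\theta\ell_i)$. By Lemma \ref{lem:simple}(b), there is a $C_1$-bi-Lipschitz homeomorphism $U_i$, supported in $B(c_i,\ell_i/2)\subset R_i$, that equals $H_w-p_i+c_i$ on $B(c_i,\ell_i/(2C_1))$. Since $U_i$ fixes $c_i$, the choice of $\theta$ ensures that this ball contains $U_i^{-1}(Q(c_i,\theta\ell_i))$. Hence $H_w\circ U_i^{-1}$ is the translation by $p_i-c_i$ on $Q(c_i,\theta\ell_i)$.

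Let $\Sigma$ equal $U_i^{-1}\circ\Sigma_i$ on each $R_i$ and the identity elsewhere. It is supported in $P_w'$, and it is $(C',C'/\delta)$-bi-Lipschitz by Lemma \ref{lem:glue}. Moreover, $H_w\circ\Sigma$ restricts to the standard map $P_i\to Q(p_i,\theta\ell_i)$.

\emph{Step 2: opening the outer collar.} Let $c$ be the center of $P_w$, and put $q=g_w(y_w)$ and $r=\Lambda\ell_w/3$. Lemma \ref{lem:box} gives a $(C,C/\delta)$-bi-Lipschitz homeomorphism $P_w\to S_w$ that is standard on $\partial P_w$ and equals $z\mapsto z-c+q$ on $P_w'$.

Since $P_w'\subset B(c,n\ell_w)$ and $nC_1\ell_w\leq r$, Lemma \ref{lem:simple}(b) gives a $C_1$-bi-Lipschitz homeomorphism, supported in $B(q,r)$, that takes $z-c+q$ to $H_w(z)-H_w(c)+q$ for every $z\in P_w'$. By Lemma \ref{lem:balls}(d), $|H_w(c)-q|\leq r$. So Lemma \ref{lem:simple}(a) gives a $2$-bi-Lipschitz homeomorphism, supported in $B(q,3r)\subset S_w$, that translates $B(q,r)$ by $H_w(c)-q$.

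Let $\Theta:P_w\to S_w$ be the composition of these three maps. It is $(C,C/\delta)$-bi-Lipschitz, it is standard on $\partial P_w$, and it equals $H_w$ on $P_w'$.

The two factors $1/\delta$ do not multiply. Indeed, $\Theta\circ\Sigma$ equals $H_w\circ\Sigma$ on $P_w'$ and equals $\Theta$ off the interior of $P_w'$. Splitting segments at $\partial P_w'$ shows that $\Theta\circ\Sigma$ is $(C'/\delta)$-Lipschitz. Its inverse is a composition of two $C'$-Lipschitz maps.

\emph{Step 3: enlarging the children.} By Lemmas \ref{lem:box} and \ref{lem:glue}, there is a $C'$-bi-Lipschitz homeomorphism $\Xi$, supported in $\bigcup_iQ(b_i,2\kappa\ell_i)$, that restricts to the standard maps $Q(b_i,\theta\ell_i)\to Q(b_i,\kappa\ell_i)$.

Both $\Phi$ and $\Xi$ are supported in $\bigcup_iB_i$, which lies in $S_w$ and misses $H_w(Z_w)$. Hence $G_w=\Xi\circ\Phi\circ\Theta\circ\Sigma$ is a $(C',C'/\delta)$-bi-Lipschitz homeomorphism $P_w\to S_w$ satisfying (G1) and (G2). By (B2), the set $Z_w\subset P_w'$ misses every $R_i$. So $G_w=H_w=g_w$ on $Z_w$, which is (G3).
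\end{proof}

\section{Proof of Theorem \ref{thm:sets} and Theorem \ref{thm:maps}}\label{sec:proof}

It remains to choose the points $b_i$ and to assemble the maps $G_w$. Suppose that, for one value of $\kappa$ and for every $w\in\W$, we have chosen points $b_{wi}$ satisfying the hypotheses of Proposition \ref{prop:cell}. Define similarities $T_w$ by $T_\varnothing=\id$ and
\begin{equation}\label{eq:T}
T_{wi}(z)=T_w\Big(b_{wi}+\frac\kappa\Lambda\big(z-g_{wi}(y_{wi})\big)\Big).
\end{equation}

\begin{Prop}\label{prop:global}
There is a $(C'(\Lambda/\kappa)^K,C'/\delta)$-bi-Lipschitz homeomorphism $G$ of $\R^n$ such that $G=T_w\circ g_w$ on $Z_w$ for every $w\in\W$. The constant $C'$ depends only on $\lambda$, $\kappa$, and the data.
\end{Prop}

\begin{proof}
The ratio of $T_w$ lies in $[(\kappa/\Lambda)^K,1]$. So every map $T_w\circ G_w:P_w\to T_w(S_w)$ satisfies the stated bounds. By (G1), this map is standard on $\partial P_w$. By (G2) and \eqref{eq:T}, it restricts to the standard maps $P_{wi}\to T_{wi}(S_{wi})$.

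Start with the standard map $P_\varnothing\to S_\varnothing$, regarded as an affine map of $\R^n$. For $k=0,\dots,K$ in turn, replace the current map by $T_w\circ G_w$ on each $P_w$ with $w$ of length $k$. These boxes are disjoint, and just before the replacement the current map is the standard map $P_w\to T_w(S_w)$ on each of them. By Lemma \ref{lem:glue}, the bounds are preserved at every stage. The set $Z_w$ misses all boxes of later generations, so (G3) completes the proof.
\end{proof}

For Theorem \ref{thm:sets} we make the target cubes small and center them on $\R^d$.

\begin{proof}[Proof of Theorem \ref{thm:sets}]
We work in setting (S). Since rescaling changes $\eps$ only by a constant factor, it suffices to cover all of $Y$ but a set of measure $\eps$. Let $\lambda$ be the least value allowed by \eqref{eq:parameters}. By (A1), we can choose $K\leq C\log(2/\eps)$ and $\delta\geq\eps/C$ so that the right side of (B3) is at most $\eps$. If $\{N\leq K\}$ is empty, then $\mu(Y)\leq\eps$ and there is nothing to prove. Otherwise we apply Proposition \ref{prop:tree}.

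Fix $w$ and use the notation of Section \ref{sec:cell}. Let $\kappa\leq1/(2n)$. We choose the points $b_i\in\R^d\cap B(g_w(y_i),\ell_i)$ one at a time. Any such choice satisfies \eqref{eq:targets}, so that $Q(b_i,2\kappa\ell_i)\subset B_i$. Thus only those $j$ with $B_j\cap B_i\neq\emptyset$ can prevent disjointness. By Lemma \ref{lem:balls}(a,b), there are at most $C$ of them, and each excludes a set of positions of $b_i$ with measure at most $(32\kappa\ell_i)^d$. So the choice is possible for some $\kappa$ that depends only on the data.

Every $T_w$ now preserves $\R^d$. The map $G$ of Proposition \ref{prop:global} therefore takes $\bigcup_wZ_w$ into $\R^d$. Since $(\Lambda/\kappa)^K\leq C\eps^{-\gamma}$ for some $\gamma\geq1$ that depends only on the data, $F=G^{-1}$ is as required.
\end{proof}

For Theorem \ref{thm:maps} we keep the target cubes at full size and stack them. Let $e_n$ be the last coordinate vector, which is orthogonal to $\R^d$.

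\begin{Lem}\label{lem:stack}
In setting (M), let $\lambda$ be sufficiently large in terms of the data. Then for every $w\in\W$ there are numbers $o_{wi}$ such that the points $b_{wi}=g(y_{wi})+o_{wi}e_n$ satisfy the hypotheses of Proposition \ref{prop:cell} with $\kappa=\Lambda$.
\end{Lem}

\begin{proof}
Fix $w$ and use the notation of Section \ref{sec:cell}. Say that $i\neq j$ \emph{conflict} if
\[ |g(y_i)-g(y_j)|\leq2n\Lambda(\ell_i+\ell_j). \]
If they do not, then $Q(b_i,2\Lambda\ell_i)$ and $Q(b_j,2\Lambda\ell_j)$ are disjoint whatever their heights.

Let $\lambda\geq8nL\Lambda$, and suppose that $i$ and $j$ conflict and $\ell_j\leq\ell_i$. Since $f$ is $L$-Lipschitz, $|y_i-y_j|\leq4nL\Lambda\ell_i\leq\lambda\ell_i/2$. By (B2),
\[ 3\lambda\ell_j\geq\rho_w(y_j)\geq\rho_w(y_i)-\lambda\ell_i/2\geq\lambda\ell_i/2. \]
So conflicting children have sizes within a factor of $6$. For fixed $i$, the boxes $R_j$ of the conflicting children have disjoint interiors, have sides at least $\ell_i/6$, and lie in $B(y_i,C\ell_i)$. Their number is therefore at most a constant $J\geq1$ that depends only on the data, and not on $\lambda$.

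Choose the heights one at a time. Each earlier conflicting child $j$ excludes an interval of values of $o_i$ of length $4\Lambda(\ell_i+\ell_j)\leq28\Lambda\ell_i$. So we can take $o_i\in[0,29J\Lambda\ell_i]$ and keep the cubes disjoint. Then
\[ Q(b_i,2\Lambda\ell_i)\subset B\big(g(y_i),(29J+2n)\Lambda\ell_i\big), \]
and \eqref{eq:targets} holds once $\lambda\geq16C_1(29J+2n)\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
We work in setting (M), with $\lambda$ fixed as in Lemma \ref{lem:stack}. Choose $K$ and $\delta\geq\eps/C$ so that the right side of (B3) is at most $\eps$. As before, we may assume that $\{N\leq K\}$ is nonempty. Then $A'=g(\bigcup_wZ_w)$ satisfies $|A\setminus A'|\leq\eps$.

Use the points of Lemma \ref{lem:stack}. Since $\kappa=\Lambda$ and $g_w=g$, every $T_w$ is a translation by a multiple of $e_n$. Proposition \ref{prop:global} gives a $(C,C/\delta)$-bi-Lipschitz homeomorphism $G$, with $C$ independent of $K$, and a function $h:A'\to\R$ such that
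\[ G(f(u))=u+h(u)e_n\qquad\text{for all }u\in A'. \]
As the last coordinate of $G\circ f$, the function $h$ is $(C/\delta)$-Lipschitz. Extend it to $\R^{n-1}\supset\R^d$ with the same constant, and define
\[ W(x',x_n)=\big(x',\,h(x')+\delta^{-1}x_n\big),\qquad\text{so that}\qquad W^{-1}(x',x_n)=\big(x',\,\delta x_n-\delta h(x')\big). \]
Thus $W$ is also $(C,C/\delta)$-bi-Lipschitz, and $W=G\circ f$ on $A'$. The homeomorphism $F=G^{-1}\circ W$ equals $f$ on $A'$. Each of $F$ and $F^{-1}=W^{-1}\circ G$ is the composition of a $C$-Lipschitz map with a $(C/\delta)$-Lipschitz map. Hence $F$ is $(C/\eps)$-bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lip}]
Extend $f$ to a $1$-Lipschitz map on $\R^d$. By \cite[Theorem II]{AS12}, there are sets $A_1,\dots,A_k$ with $\HH^d_\infty(f([0,1]^d\setminus\bigcup_jA_j))\leq\eps/2$ such that each $f|_{A_j}$ extends to an $L$-bi-Lipschitz map $F_j:\R^d\to\R^n$. Here $k$ and $L$ are bounded in terms of $n$ and $\eps$. The set $E=\bigcup_jF_j(\R^d)$ is uniformly rectifiable, with constant depending only on $n$ and $\eps$. If $E$ misses $f([0,1]^d)$, there is nothing to prove. Otherwise $f([0,1]^d)\subset B(x,\sqrt d)$ for some $x\in E$, and we apply Theorem \ref{thm:sets} to this ball with total error at most $\eps/2$.
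\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ur}]
Assume that $r=1$ and $\eps<1$, and let $A$ be the domain of $f$. Theorem \ref{thm:sets} gives an $M_1$-bi-Lipschitz homeomorphism $F_1$ with $\HH^d(A\setminus F_1(\R^d))\leq\eps/2$. The set $F_1^{-1}(A)\cap\R^d$ has diameter at most $2M_1$, and $f\circ F_1$ is $LM_1$-bi-Lipschitz on it. By Theorem \ref{thm:maps} and rescaling, this map agrees with a homeomorphism $F_2$ of controlled bi-Lipschitz constant off a set of measure $\eps/(2M_1^d)$. Take $F_2\circ F_1^{-1}$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We finish by showing that a power of $1/\eps$ cannot be avoided. For $d=2$ and $n=3$, part (b) matches the bound in Theorem \ref{thm:maps}.

\begin{Prop}\label{prop:lower}
There is $c=c(n)>0$ such that the following hold for all sufficiently small $\eps>0$ and all $M$-bi-Lipschitz homeomorphisms $F$ of $\R^n$.
\begin{enumerate}[(a)]
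\item Let $E$ be the unit sphere of $\R^{d+1}\subset\R^n$. If $\HH^d(E\setminus F(\R^d))\leq\eps$, then $M\geq c\eps^{-1/(2d)}$.
\item Let $d<n<2d$. There are a compact set $A\subset[0,1]^d$ and a bi-Lipschitz map $f:A\to\R^n$, independent of $\eps$ and $F$, such that $|\{u\in A:F(u)\neq f(u)\}|\leq\eps$ implies $M\geq c\eps^{-1/\lfloor n/2\rfloor}$.
\end{enumerate}
\end{Prop}

\begin{proof}
For (a), every point of $E$ is within $C\eps^{1/d}$ of $F(\R^d)$. So $F^{-1}(E)$ lies within $CM\eps^{1/d}$ of $\R^d$. By the Borsuk--Ulam theorem, $\pi_{\R^d}\circ F^{-1}$ takes the same value at some pair of points $\pm x\in E$. Hence
\[ 2/M\leq|F^{-1}(x)-F^{-1}(-x)|\leq CM\eps^{1/d}. \]

For (b), let $p=\lfloor n/2\rfloor$ and $q=n-1-p$, so that $1\leq q\leq p\leq d-1$. In two disjoint balls contained in $[0,1]^d$, take round spheres of dimensions $p$ and $q$ with closed tubular neighborhoods $A_1\cong\mathbb S^p\times\mathbb B^{d-p}$ and $A_2\cong\mathbb S^q\times\mathbb B^{d-q}$. In $\R^n$, take round spheres of the same dimensions with linking number $\pm1$. Their normal bundles are trivial. So there is a smooth embedding $f$ of $A=A_1\cup A_2$ into $\R^n$ that takes the first pair of spheres onto the second. By compactness, $f$ is bi-Lipschitz.

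Suppose that $F=f$ off a subset of $A$ of measure $\eps$. By Fubini's theorem, there are slices $\Gamma_1=\mathbb S^p\times\{z_1\}$ and $\Gamma_2=\mathbb S^q\times\{z_2\}$ on which this subset has spherical measure at most $C\eps$. Every point of $\Gamma_1\cup\Gamma_2$ is then within $C\eps^{1/p}$ of a point where $F=f$. Therefore $|F-f|\leq CM\eps^{1/p}$ on $\Gamma_1\cup\Gamma_2$.

If this bound were less than $\frac12\dist(f(A_1),f(A_2))$, the linear homotopy from $f$ to $F$ would keep the images of $\Gamma_1$ and $\Gamma_2$ disjoint. Then $F(\Gamma_1)$ and $F(\Gamma_2)$ would have linking number $\pm1$. This is impossible, because $\Gamma_1$ and $\Gamma_2$ lie in disjoint balls and $F$ is a homeomorphism of $\R^n$. Hence $M\geq c\eps^{-1/p}$.
\end{proof}

\end{document}
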